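# Solving Tall Matrix Games in Time $\tilde O(nd+d\sqrt n/\varepsilon)$ by a Stochastic Primal-Dual Algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that minimizes the maximum of $n$ linear functions over the $d$-dimensional Euclidean ball or simplex to accuracy $\varepsilon$ in time $\tilde O(nd+d\sqrt n/\varepsilon)$. It returns strategies for both players. For dense games with $n\gg d$ this improves the variance-reduced bound of Carmon, Jin, Sidford and Tian by a factor $\sqrt{n/d}$ in the term that depends on $\varepsilon$. It also improves the ball acceleration bound of Carmon, Jambulapati, Jin and Sidford. The running time is nearly linear for all $\varepsilon\ge n^{-1/2}$. The method is a stochastic primal-dual hybrid gradient algorithm whose dual variable is damped on all dyadic time scales. We obtain faster algorithms for hard-margin classification and minimum enclosing balls as consequences.

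## 1. Introduction

Many problems in game theory, machine learning and computational geometry ask to minimize the largest of $n$ linear functions of $d$ variables. Examples are zero-sum games, hard-margin support vector machines and, after a reduction, the minimum enclosing ball. Often $n$ is much larger than $d$.

If the maximum is replaced by an *average* of Lipschitz losses, the stochastic primal-dual hybrid gradient algorithm (SPDHG) of Chambolle, Ehrhardt, Richtárik and Schönlieb [11] exploits this shape well. After the usual smoothing and regularization, it reaches accuracy $\varepsilon$ in time $\tilde O(nd+d\sqrt n/\varepsilon)$. To our knowledge, it has been open whether the maximum can be minimized equally fast. Even nearly linear time at the statistical accuracy $\varepsilon=n^{-1/2}$ was not known for general $n$ and $d$. The obstacle is that a maximum is governed by a few rows, which change during the run and have to be found among all $n$.

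We show that the maximum is no more expensive than the average. From SPDHG we take the central idea: store the dual vector, update few of its entries, and correct the primal step by one sampled entry divided by its probability. The error of this correction is charged to the movement of the dual variable. We strengthen the dual step so that its movement is bounded on every time scale. The same bound then also pays for finding the rows whose stored values have become inaccurate.

**Related Work.** Let $n\ge d$. Deterministic first-order methods need time $\tilde O(nd/\varepsilon)$ [19, 21], and sampling methods need $\tilde O(n/\varepsilon^2)$ [13, 17]. Variance reduction gives $\tilde O(nd+n\sqrt d/\varepsilon)$ [10], see also [2]. The closest work is that of Carmon, Jambulapati, Jin and Sidford [9], who find a primal solution in time
$$\tilde O\big(nd+n(d/\varepsilon)^{2/3}+d/\varepsilon^2\big).$$
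They leave open both the use of variance reduction and the recovery of a dual solution. Interior point methods solve the simplex case in time $\tilde O(nd+d^{2.5})$ [5] or in about the time of an $n\times n$ matrix multiplication [14]. Other recent work counts matrix-vector products [18] or treats packing and covering programs [16].

Several of our tools are borrowed. Heavy hitter sketches with dyadic checks and exact verification come from interior point methods [5, 6], and related sketches were used for games in [9]. The tree search follows [15]. Combining entropy with a weak logarithmic barrier, and using a barrier to control movement, are ideas from bandit algorithms [7, 22]. Our proximal terms on several scales resemble recursive regularization [3]. Lemma 4.4 is a Rademacher–Menshov chaining argument, and Lemma 4.5 uses the auxiliary sequence of [20].

### 1.1. Contributions

**Better Running Time.** We solve the game in time $\tilde O(nd+d\sqrt n/\varepsilon)$ (Theorem 6.1). Since $2d\sqrt n/\varepsilon\le nd+d/\varepsilon^2$, this is never worse than [9], up to logarithms. It is smaller than the bound of [5] if $n\ll d^{3/2}$ and $\varepsilon\gg\sqrt n\,d^{-3/2}$.

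**Nearly Linear Time.** For $\varepsilon=n^{-1/2}$ the running time is $\tilde O(nd)$. The bounds of [10] and [9] are $\tilde O(n^{3/2}d^{1/2})$ and $\tilde O(n^{4/3}d^{2/3})$ in this case.

**Both Strategies.** The algorithm returns a primal and a dual solution with a verified gap.

**Control on All Time Scales.** We introduce a dual step whose squared displacements over all dyadic time intervals have a polylogarithmic sum in expectation. This is the main new ingredient.

## 2. General Problem

We consider two setups. Each consists of a norm, a set $\mathbb X\subset\mathbb R^d$, a starting point $x^0$ and a Bregman distance $V$ with $V(x^0,x)\le\Theta$ on $\mathbb X$.

- *Ball:* the Euclidean norm and its unit ball, $x^0=0$, $V(x,x')=\frac12\|x-x'\|^2$ and $\Theta=\frac12$.
- *Simplex:* the $\ell^1$-norm and the probability simplex, $x^0$ uniform, $V(x,x')=\sum_l x'_l\log(x'_l/x_l)$ and $\Theta=\log d$.

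The step $x^+=\operatorname{prox}_x(g):=\arg\min_{x'\in\mathbb X}\langle g,x'\rangle+V(x,x')$ costs $O(d)$ operations and satisfies
$$\langle g,x^+-x'\rangle\le V(x,x')-V(x^+,x')-\tfrac12\|x^+-x\|^2\qquad(x'\in\mathbb X).\tag{2.1}$$

Let $A\in\mathbb R^{n\times d}$, $n\ge2$, have rows $a_i$ of dual norm at most one. Then $\|Ax\|_\infty\le\|x\|$ and $\|A^\top y\|_*\le\|y\|_1$. For $c\in\mathbb R^n$ and the probability simplex $\Delta_n$, we consider the saddle point problem
$$\min_{x\in\mathbb X}\max_{p\in\Delta_n}\langle p,Ax-c\rangle,\qquad \operatorname{Gap}(x,p):=\max_i(Ax-c)_i-\min_{x'\in\mathbb X}\langle p,Ax'-c\rangle.\tag{2.2}$$
It reduces by bisection to the following *alternative problem*. Given $b\in[-1,1]^n$, find
$$\text{either }x\in\mathbb X\text{ with }Ax\le b+\varepsilon\mathbf 1,\qquad\text{or }p\ge0\text{ with }\min_{x\in\mathbb X}\langle p,Ax-b\rangle>0.\tag{2.3}$$
Either answer can be checked in time $O(nd)$. Arithmetic operations, $\exp$, $\log$ and random draws have unit cost. The notation $\tilde O$ hides powers of $\ell:=\log(nd/\varepsilon)$.

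## 3. Algorithm

We solve (2.3) for $\varepsilon\le n^{-1/2}$. For an integer $m\ge1$, put
$$K=2^m,\quad Y=100(\Theta+m),\quad L=\log(4nY),\quad\eta=\frac1{3000\,mY\sqrt{nL}},\quad\beta=\frac1{6m}.$$
We take the smallest $m$ with $\eta K\ge2L/\varepsilon$. Then
$$K\ge n,\qquad m,Y=O(\ell),\qquad L=O(m),\qquad K=O(\ell^{7/2}\sqrt n/\varepsilon).$$

The dual variable is parametrized by the derivative $\psi$ of a convex function $\Psi$,
$$\Psi(w)=\begin{cases}-\log(1-w)&w\le0\\ e^w-1&w\ge0,\end{cases}\qquad\psi(w)=\begin{cases}1/(1-w)&w\le0\\ e^w&w\ge0.\end{cases}$$
With $s(w):=\max\{1,1-w\}=\max\{1,1/\psi(w)\}$ we have $(\log\psi)'=1/s$.

A *block of level* $j\in\{0,\dots,m\}$ is a set $\{(l-1)2^j+1,\dots,l2^j\}\subset\{1,\dots,K\}$. Given a sequence $z^0=0,z^1,z^2,\dots$, the *anchor* $z^k_{[j]}$ is the mean of $z$ over the level-$j$ block preceding the one that contains $k$. It is zero if there is no preceding block. In particular, $z^k_{[0]}=z^{k-1}$. The anchors carry the weights $\gamma_0=1$ and $\gamma_j=1/(4m)$ for $j\ge1$.

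Let $\hat A=(A,-b)$, with rows $\hat a_i$. A vector $z^k\in\mathbb R^{d+1}$ represents the dual iterate implicitly through
$$w^k:=\hat Az^k,\qquad y_i^k:=\psi(w_i^k)/n,\qquad y^{-1}:=y^0.$$
The algorithm also stores an approximation $\tilde y^k$ of $y^k$, which defines the scales $s_i^k:=\max\{1,1/(n\tilde y_i^k)\}$.

> **Algorithm 1** (SPDHG with multiscale damping). **Initialize:** $z^0=0$, $\tilde y^0=\mathbf 1/n$.
>
> For $k=1,\dots,K$:
>
> 1. Draw $i=i_k$ with probability $q_i=\tilde y_i^{k-1}/\|\tilde y^{k-1}\|_1$.
> 2. Set $\bar y^k=\tilde y^{k-1}+q_i^{-1}(2y_i^{k-1}-y_i^{k-2}-\tilde y_i^{k-1})\,\mathbf e_i$.
> 3. Set $x^k=\operatorname{prox}_{x^{k-1}}(\eta A^\top\bar y^k)$.
> 4. Solve $\sum_{j=0}^m\gamma_j2^{-j}(z^k-z^k_{[j]})=\eta\,(x^k,1)$ for $z^k$.
> 5. For every $j$ such that $2^j$ divides $k$, find
> $$H_j^k=\{l:\ |\langle\hat a_l,z^k-z^{k-2^j}\rangle|\ge\beta s_l^{k-1}\}.$$
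> 6. *Refresh* the rows $l\in\{i_k,\ 1+(k\bmod n)\}\cup\bigcup_jH_j^k$ by setting $\tilde y_l^k=y_l^k$. Keep all other entries.
> 7. If $\|\tilde y^k\|_1>Y$ (*overflow*), stop and return the vector $p$ defined below.
>
> Return $\bar x=\frac1K\sum_{k=1}^Kx^k$.

Let $N\le K$ be the last iteration that is carried out. The dual output is a stratified sample of $y^\Sigma:=\sum_{k=1}^Ny^k$.

For each row $i$, split $\{1,\dots,N\}$ into the maximal intervals on which $\tilde y_i^{k-1}$ stems from the same refresh. Cut each interval into *pieces* of length $\lfloor Y/\tilde y_i^{k-1}\rfloor\ge1$, the last one possibly shorter. Draw $k_P$ uniformly and independently from each piece $P$, and set
$$p_i:=\sum_{P\text{ piece of row }i}|P|\,y_i^{k_P}\ge0.\tag{3.1}$$

**Remark 1.** Steps 1–3 are the extrapolated step of SPDHG. The conditional mean of $\bar y^k$ is $2y^{k-1}-y^{k-2}$, the extrapolation of the deterministic method [12]. As $A^\top\tilde y^k$ is kept in memory, these steps evaluate a single row.

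**Remark 2.** With only the level $j=0$, step 4 would be an ordinary mirror step. This controls the distance between consecutive iterates, but the squared displacement over $2^j$ steps could be $2^j$ times the sum of the squared steps. The other levels remove this loss. The logarithmic branch of $\Psi$ ensures that the movement of rows with tiny weight is controlled as well.

## 4. Convergence

Put $r^k:=\eta(Ax^k-b)$ for $k\le N$ and $r^k:=0$ for $N<k\le K$. For the analysis we continue $w^k$ and $y^k$ up to $k=K$, so that
$$\sum_{j=0}^m\gamma_j2^{-j}(w^k-w^k_{[j]})=r^k\qquad(1\le k\le K).\tag{4.1}$$
Let $D(u,w):=\Psi(u)-\Psi(w)-\psi(w)(u-w)$. For a block $I$ of level $j$, let $w^I$ be the common value of $w^k_{[j]}$, $k\in I$. We define the *dissipation* by
$$\delta_i(I):=\frac1{|I|}\sum_{k\in I}D(w_i^I,w_i^k),\qquad\mathcal D:=\frac1n\sum_{i=1}^n\sum_I\delta_i(I),$$
where $I$ runs over the blocks of all levels.

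**Theorem 4.1.** *Let $\varepsilon\le n^{-1/2}$ and $b\in[-1,1]^n$. If Algorithm 1 returns $\bar x$, then $A\bar x\le b+\varepsilon\mathbf 1$. The probability that it returns a vector $p$ which violates (2.3) is at most $1/8$. Moreover,*
$$\mathbb E\,\mathcal D\le28\,mYL.\tag{4.2}$$

**Remark 3.** The theorem does not assume that $Ax\le b$ is feasible. The bound (4.2) holds in either case and determines the running time in Section 5.

We use four lemmas, whose proofs are in the appendix. The first says that the stored values stay accurate.

**Lemma 4.2.** *For $1\le k\le K$ we have $\|w^k-w^{k-1}\|_\infty\le4\eta$. For $0\le k\le N$ and all $i$,*
$$\tfrac12y_i^k\le\tilde y_i^k\le2y_i^k,\qquad s(w_i^k)\le\tfrac43s_i^k.$$
*For $1\le k\le N$, the vectors $y^{k-2},y^{k-1},y^k$ are at most $4\tilde y^{k-1}$ entrywise. Hence $\|y^k\|_1\le4Y$ and $w^k\le L\mathbf 1$.*

The second is an energy estimate for the potential $\Phi(w):=\frac1n\sum_i\Psi(w_i)+\log K$.

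**Lemma 4.3.** *We have $\|y^N\|_1\le\Phi(w^N)+1$ and*
$$\sum_{k\le N}r^k\le\tfrac54L\mathbf 1,\qquad\max\Big\{\Phi(w^N),\frac{\mathcal D}{4m}\Big\}\le m+\sum_{k\le N}\langle y^k,r^k\rangle.\tag{4.3}$$

The third turns dissipation into a bound on displacements. We use the following metric on $\mathbb R$:
$$\varrho(u,w):=\max\Big\{\big|\sqrt{\psi(u)}-\sqrt{\psi(w)}\big|,\ \tfrac12\min\{1,|\log\psi(u)-\log\psi(w)|\}\Big\}.$$
For a set $T$ of times, let $\operatorname{osc}_i(T):=\max_{k,l\in T}\varrho(w_i^k,w_i^l)$. For a block $I$, let $\bar I:=I\cup\{\min I-1\}$.

**Lemma 4.4.** *For every level $j$,*
$$\frac1n\sum_{i=1}^n\ \sum_{I\text{ of level }j}\operatorname{osc}_i(\bar I)^2\le48\,m\mathcal D.$$

The last lemma bounds sampling errors uniformly over $\mathbb X$.

**Lemma 4.5.** *Let $\alpha^1,\alpha^2,\dots\in\mathbb R^n$ be a finite martingale difference sequence, and let $b^k\in[-1,1]^n$ be predictable. Then*
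$$\mathbb E\Big[\max_{x\in\mathbb X}\eta\sum_k\langle\alpha^k,Ax-b^k\rangle\Big]_+\le\Theta+1+2\eta^2\sum_k\mathbb E\|\alpha^k\|_1^2.$$

*Proof of Theorem 4.1.* If there is no overflow, then $N=K$ and $\eta K(A\bar x-b)=\sum_kr^k\le\frac54L\mathbf 1$. The first assertion follows from the choice of $m$. We prove the others in four steps.

*Step 1: the sampling error.* Define
$$T_k:=\{\max(0,k-n),\dots,k\},\qquad v_k:=\frac1n\sum_i\operatorname{osc}_i(T_k)^2,\qquad Q:=\eta^2Y\,\mathbb E\sum_{k\le N}v_k.$$
All iterates are bounded, so $Q$ is finite. Take $j=\lceil\log_2n\rceil\le m$. Then $T_k\subset\bar I\cup\bar I'$, where $I$ is the level-$j$ block containing $k$ and $I'$ is its predecessor, if there is one. The sets $\bar I$ and $\bar I'$ share a point. As $2^j<2n$, Lemma 4.4 gives
$$\sum_{k\le N}v_k\le4\cdot2^j\cdot48\,m\mathcal D\le384\,nm\mathcal D.\tag{4.4}$$

Fix $k\le N$ and write $|u|_k^2:=\sum_iu_i^2/\tilde y_i^{k-1}$. Since $\|\tilde y^{k-1}\|_1\le Y$, Cauchy–Schwarz gives $\|u\|_1\le\sqrt Y|u|_k$.

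Because of the cyclic refresh, $\tilde y_i^{k-1}$ equals $y_i^{k'}$ for some $k'\in T_k$. For $l\in\{k-2,k-1,k\}$, Lemma 4.2 therefore yields
$$|y_i^l-\tilde y_i^{k-1}|\le\frac{\operatorname{osc}_i(T_k)}{\sqrt n}\cdot3\sqrt{\tilde y_i^{k-1}},\qquad\text{so}\qquad|y^l-\tilde y^{k-1}|_k\le3\sqrt{v_k}.\tag{4.5}$$
Let $\mathbb E_k$ denote the expectation given the first $k-1$ iterations. By the choice of $q$,
$$\mathbb E_k\|\bar y^k-\tilde y^{k-1}\|_1^2=\|\tilde y^{k-1}\|_1\,|2y^{k-1}-y^{k-2}-\tilde y^{k-1}|_k^2\le81Yv_k.$$
Set $\alpha^k:=\bar y^k-(2y^{k-1}-y^{k-2})$ for $k\le N$ and $\alpha^k:=0$ otherwise. These are martingale differences, because the first $k-1$ iterations decide whether $k\le N$. The triangle inequality and (4.5) give
$$\eta^2\sum_k\mathbb E\|\alpha^k\|_1^2\le324Q,\qquad\eta^2\,\mathbb E\sum_{k\le N}\|\bar y^k-y^{k-1}\|_1^2\le144Q.\tag{4.6}$$

*Step 2: the primal steps.* Let
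$$\mathcal R:=\max_{x\in\mathbb X}\eta\sum_{k\le N}\langle y^k,A(x^k-x)\rangle,\qquad\Delta^k:=y^k-y^{k-1}.$$
Then $y^k-\bar y^k=\Delta^k-\Delta^{k-1}-\alpha^k$ and $\Delta^{k-1}+\alpha^k=\bar y^k-y^{k-1}$. Hence
$$\begin{aligned}\langle y^k,A(x^k-x)\rangle={}&\langle A^\top\bar y^k,x^k-x\rangle-\langle\bar y^k-y^{k-1},A(x^k-x^{k-1})\rangle\\&+\langle\Delta^k,A(x^k-x)\rangle-\langle\Delta^{k-1},A(x^{k-1}-x)\rangle\\&+\langle\alpha^k,Ax-Ax^{k-1}\rangle.\end{aligned}$$
By (2.1) and Young's inequality, $\eta$ times the first line on the right is at most
$$V(x^{k-1},x)-V(x^k,x)+\tfrac12\eta^2\|\bar y^k-y^{k-1}\|_1^2.$$
The second line telescopes, with $\Delta^0=0$. By Lemma 4.2, $\eta$ times its sum is at most
$$2\eta\|\Delta^N\|_1\le2\eta(e^{4\eta}-1)\|y^{N-1}\|_1\le20\eta^2Y\le1.$$
We apply Lemma 4.5 to the third line, with $b^k=Ax^{k-1}$. Together with (4.6) this gives
$$\mathbb E\,\mathcal R_+\le2\Theta+2+720Q.\tag{4.7}$$

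*Step 3: the dissipation.* For every $x\in\mathbb X$,
$$\sum_{k\le N}\langle y^k,r^k\rangle\le\mathcal R+\eta\langle y^\Sigma,Ax-b\rangle.\tag{4.8}$$
Choose $x=\frac1N\sum_{k\le N}x^k$. By Lemmas 4.2 and 4.3, the last term is
$$\frac1N\Big\langle y^\Sigma,\sum_{k\le N}r^k\Big\rangle\le4Y\cdot\tfrac54L=5YL.$$
Since $m+2\Theta+2\le YL$, we obtain from (4.3) and (4.7) that
$$\mathbb E\,\mathcal D\le4m(6YL+720Q).$$
Inserting this in (4.4) and using the value of $\eta$ leads to
$$720Q\le\frac{720\cdot1536}{3000^2}\Big(6+\frac{720Q}{YL}\Big)\le\frac{6+720Q}7.$$
Thus $720Q\le1$. This proves (4.2) and also $\mathbb E\,\mathcal R_+\le2\Theta+3$.

*Step 4: the dual output.* Define $p$ by (3.1) for every run, and condition on the run. Then $y^\Sigma-p$ is the sum of the independent, centered vectors
$$\alpha^P:=\Big(\sum_{k\in P}y_i^k-|P|\,y_i^{k_P}\Big)\mathbf e_i,$$
where $i$ is the row of the piece $P$. On $P$, the value $\tilde y_i^{k-1}$ is constant and $|P|\tilde y_i^{k-1}\le Y$. Therefore
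$$\mathbb E\|\alpha^P\|_1^2\le|P|\sum_{k\in P}(y_i^k-\tilde y_i^{k-1})^2\le Y\sum_{k\in P}\frac{(y_i^k-\tilde y_i^{k-1})^2}{\tilde y_i^{k-1}}.$$
By (4.5), these terms add up to at most $9Y\sum_{k\le N}v_k$. Let $\mathcal E:=\max_x\eta\langle y^\Sigma-p,Ax-b\rangle$. Lemma 4.5 and averaging over the run give
$$\mathbb E\,\mathcal E_+\le\Theta+1+18Q\le\Theta+2.$$

In the case of an overflow, $\Phi(w^N)\ge\|y^N\|_1-1>Y/2-1$. By (4.3) and (4.8), every $x\in\mathbb X$ then satisfies
$$\eta\langle p,Ax-b\rangle\ge\Phi(w^N)-m-\mathcal R-\mathcal E>50\Theta+48-\mathcal R_+-\mathcal E_+.$$
By Markov's inequality, $p$ is returned and violates (2.3) with probability at most $(3\Theta+5)/(50\Theta+48)\le1/8$. ∎

## 5. Running Time

The only step that involves all rows is the search for the sets $H_j^k$. We show that its total cost is governed by $\mathcal D$.

**Theorem 5.1.** *For $\varepsilon\le n^{-1/2}$, there is a randomized algorithm that always solves (2.3) and has expected running time $O(\ell^9d\sqrt n/\varepsilon)$.*

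**Remark 4.** This corresponds to $\tilde O(\sqrt n/\varepsilon)$ vector operations. Minimizing the maximum of $n$ general convex Lipschitz functions requires $\Omega(n\varepsilon^{-2/3})$ oracle calls in high dimension [8]. Our implementation uses linearity by adding up rows in advance.

We use the following form of the Johnson–Lindenstrauss lemma [1]. If $G\in\{\pm1\}^{R\times n}$ has independent uniform entries and $\zeta\in\mathbb R^n$ is fixed, then with probability at least $1-2e^{-R/24}$,
$$\tfrac12\|\zeta\|_2^2\le R^{-1}\|G\zeta\|_2^2\le\tfrac32\|\zeta\|_2^2.\tag{5.1}$$

*Proof of Theorem 5.1.* Step 5 makes one *query* for each completed block $I=\{k-2^j+1,\dots,k\}$, so there are fewer than $2K$ queries. The query asks for the entries of modulus at least one in the vector
$$\zeta^I_i:=\frac{w_i^k-w_i^{k-2^j}}{\beta s_i^{k-1}}.$$
Put $\mathcal W:=\sum_I\sum_i\min\{1,(\zeta_i^I)^2\}$, summed over all queries.

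We first bound $\mathcal W$. Lemma 4.2 gives $s(w_i^k)\le\frac43s_i^{k-1}+4\eta\le2s_i^{k-1}$. Let $\varrho=\varrho(w_i^k,w_i^{k-2^j})$.

If $\varrho<\frac12$, then $\log\psi$ changes by at most $2\varrho<1$ between these two points. On the segment joining them we thus have $s\le e\,s(w_i^k)$. Since $(\log\psi)'=1/s$, it follows that $|w_i^k-w_i^{k-2^j}|\le4e\varrho\,s_i^{k-1}$. If $\varrho\ge\frac12$, then $1\le2\varrho$. In both cases,
$$\min\{1,|\zeta_i^I|\}\le11\beta^{-1}\operatorname{osc}_i(\bar I).$$
Summing Lemma 4.4 over the $m+1$ levels and using (4.2) gives
$$\mathcal W=O(m^4n\mathcal D),\qquad\mathbb E\,\mathcal W=O(\ell^7n).\tag{5.2}$$

Next we describe the search. Draw $G$ with $R=\lceil24\log(64nK)\rceil=O(m)$ rows, and let $G_i$ be its columns. Arrange the rows of $\hat A$ as the leaves of a balanced binary tree. A node $B\subset\{1,\dots,n\}$ stores
$$M_B:=\sum_{i\in B}\frac{G_i\,\hat a_i^\top}{\beta s_i}\in\mathbb R^{R\times(d+1)},$$
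with the current scales $s_i$. Building the tree takes time $O(mnd)$. A refresh changes one path and takes time $O(m^2d)$.

For a query, let $h=z^k-z^{k-2^j}$. Then $M_Bh=G\zeta_B^I$, where $\zeta^I_B$ is $\zeta^I$ with the entries outside $B$ set to zero. Starting at the root, we *accept* a node if $\|M_Bh\|_2^2\ge R/2$ and then visit its children. Accepted leaves are tested exactly.

Suppose that (5.1) holds for all vectors $\zeta_B^I$. Then every ancestor of a row in $H_j^k$ is accepted, as is its leaf, so the answer is exact. Moreover, each accepted node satisfies $\|\zeta^I_B\|_2^2\ge\frac13$, and hence $\sum_{i\in B}\min\{1,(\zeta_i^I)^2\}\ge\frac13$. Nodes of equal depth are disjoint. All queries together therefore visit $O(K+m\mathcal W)$ nodes, at a cost of $O(md)$ each.

To deal with adaptivity, consider Algorithm 1 run with the exact sets $H_j^k$. This run is independent of $G$. By a union bound, (5.1) holds for all its queries and nodes with probability at least $7/8$. On this event, induction over $k$ shows that the implemented run coincides with it.

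The remaining costs are as follows.

- Steps 1–4 take time $O(md)$ per iteration. We keep $A^\top\tilde y^k$, a tree of partial sums of $\tilde y^k$, and for each level the anchor, a running sum and the last checkpoint of $z$.
- There are at most $2K+\mathcal W$ refreshes.
- For (3.1) we record all $z^k$ and all refreshes. Since $\lfloor u\rfloor\ge u/2$ for $u\ge1$, there are at most $\sum_{k\le N}2\|\tilde y^{k-1}\|_1/Y\le2K$ pieces of full length. There is at most one shorter piece per refresh, plus one per row. Each piece costs $O(d)$.

The total time is $O(m^2d(K+n+\mathcal W))$. By (5.2), Markov's inequality and $n\le\sqrt n/\varepsilon$, this is $O(\ell^9d\sqrt n/\varepsilon)$ except with probability $1/8$. With Theorem 4.1, a run solves (2.3) within this time with probability at least $5/8$. We abort a run that exceeds the time bound, check each answer in time $O(nd)$, and repeat until one is correct. ∎

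## 6. Matrix Games and Applications

**Theorem 6.1.** *In both setups, for every $c\in\mathbb R^n$ and $0<\varepsilon\le\frac12$, one can compute $x\in\mathbb X$ and $p\in\Delta_n$ with $\operatorname{Gap}(x,p)\le\varepsilon$ in expected time*
$$O\big(\ell^{10}\,(nd+d\sqrt n/\varepsilon)\big).$$

*Proof.* Shift $c$ so that $\min_ic_i=c_{i_0}=0$. Rows with $c_i>2$ never attain the maximum, so we delete them. If one row remains, the problem is trivial.

We maintain an interval $[\lambda_-,\lambda_+]$ and a pair $(x,p)$ with
$$\max_i(Ax-c)_i\le\lambda_++\varepsilon/2,\qquad\min_{x'\in\mathbb X}\langle p,Ax'-c\rangle\ge\lambda_-.$$
Initially we take $[-1,1]$ and $(x^0,\mathbf e_{i_0})$. For the midpoint $\lambda$, apply Theorem 5.1 to $A/3$ and $b=(c+\lambda\mathbf 1)/3$ with accuracy $\min\{\varepsilon/6,n^{-1/2}\}$. A primal answer allows us to set $\lambda_+=\lambda$. A dual answer, once normalized, allows us to set $\lambda_-=\lambda$. After $O(\log(1/\varepsilon))$ rounds the interval has length at most $\varepsilon/2$. ∎

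**Example 1** (Zero-sum games). Both strategies are returned, so we may transpose the game. An $\varepsilon$-equilibrium of an $n\times d$ game with payoffs in $[-1,1]$ is thus found in expected time
$$\tilde O\Big(nd+\min\{n,d\}\sqrt{\max\{n,d\}}/\varepsilon\Big).$$

**Example 2** (Hard-margin classification). Suppose that $n$ labeled points in the unit ball are separated with margin $\gamma$ by a hyperplane through the origin. Take as rows the points multiplied by minus their labels. Theorem 6.1 with accuracy $\varepsilon\gamma$ gives a separator with margin $(1-\varepsilon)\gamma$ in expected time $\tilde O(nd+d\sqrt n/(\varepsilon\gamma))$, where the logarithms now include $1/\gamma$.

For the next problem, the earlier bounds are $\tilde O(nd+n\sqrt{d/\varepsilon})$ [4] and $\tilde O(nd+nd^{2/3}\varepsilon^{-1/3}+d/\varepsilon)$ [9].

**Corollary 6.2** (Minimum enclosing ball). *Given $u_1,\dots,u_n\in\mathbb R^d$, an enclosing ball whose radius is at most $1+\varepsilon$ times the smallest possible can be found in expected time $\tilde O(nd+d\sqrt{n/\varepsilon})$.*

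*Proof.* Scale so that $\max_i\|u_i-u_1\|=1$. The function $f(x)=\max_i\frac12\|x-u_i\|^2$ is 1-strongly convex, and its minimizer $x^\sharp$ satisfies $\frac18\le f(x^\sharp)\le\frac12$.

Suppose that we know a point $x$ with $\|x-x^\sharp\|\le r\le1$. Initially $x=u_1$ and $r=1$. For each $\rho\in\{r/16,2r/16,\dots,r\}$, minimize
$$f_\rho(h):=\max_i\Big\{\tfrac12\|x-u_i\|^2+\rho\langle x-u_i,h\rangle+\tfrac12\rho^2\Big\}\ge f(x+\rho h)$$
over $\|h\|\le1$ to accuracy $r^2/16$. The slopes have norm at most $2r$, so Theorem 6.1 does this in time $\tilde O(nd+d\sqrt n/r)$.

For the smallest $\rho\ge\|x-x^\sharp\|$ we have $\min f_\rho\le f(x^\sharp)+r^2/16$. The best of the 16 candidates $x+\rho h$ therefore has value at most $f(x^\sharp)+r^2/8$, and it lies within $r/2$ of $x^\sharp$. We halve $r$ and repeat. After the first round with $r^2\le\varepsilon$, the value is at most $(1+\varepsilon)f(x^\sharp)$. ∎

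## 7. Conclusions and Future Work

We have shown that the running time which SPDHG attains for averages of Lipschitz losses can also be attained for the maximum of linear functions. One estimate on the movement of the dual variable pays for the sampling error, for the search for outdated rows and for the recovery of the dual solution.

The result is theoretical, and we have not optimized its constants or logarithmic factors. Two questions remain. First, our sketches are dense, so the bound involves $nd$ rather than the number of nonzero entries. Second, we do not claim optimality for $\varepsilon\ll n^{-1/2}$. The bound for interior point methods suggests asking whether $\tilde O(nd+d^{3/2}/\varepsilon)$ is possible.

## Appendix A. Postponed Proofs

*Proof of Lemma 4.2.* Let $g:=\max_{k\le K}\|w^k-w^{k-1}\|_\infty$. The anchor $w^k_{[j]}$ is a mean of iterates that are at most $2^{j+1}$ steps old. Hence $\|w^k-w^k_{[j]}\|_\infty\le2^{j+1}g$. Isolating the term $j=0$ in (4.1) gives
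$$g\le2\eta+\sum_{j=1}^m2\gamma_jg=2\eta+g/2,$$
so $g\le4\eta$.

Let $k_0\le k$ be the time of the last refresh of row $i$, with $k_0=0$ if there was none. Then $s_i^k=s(w_i^{k_0})$. The set $\{k_0+1,\dots,k\}$ is a disjoint union of at most $2m$ blocks, and row $i$ was not selected in step 5 at the end of any of them. Therefore
$$|w_i^k-w_i^{k_0}|\le2m\beta s_i^k=s_i^k/3.$$
As $s$ is 1-Lipschitz, it takes values in $[\frac23s_i^k,\frac43s_i^k]$ between these two points. So $\log\psi$ changes by at most $\frac12<\log2$, which proves the second assertion.

Finally, $\log\psi$ is 1-Lipschitz. Consecutive vectors $y^k$ thus differ entrywise by a factor of at most $e^{4\eta}\le2$. The last assertions follow from this and from $\|\tilde y^{k-1}\|_1\le Y$ for $k\le N$. ∎

*Proof of Lemma 4.3.* By Lemma 4.2, all entries of all iterates and anchors are at least $-4\eta K\ge1-K$. On this range,
$$\Psi(w)+\log K\ge\max\{0,\psi(w)-1\}.$$
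This gives $\Phi\ge0$ at all these points, as well as the first assertion.

Fix a level $j$ and a time $\tau\le K$. Let $u$ be the mean of $w$ over the last level-$j$ block contained in $\{1,\dots,\tau\}$, with $u=0$ if there is none. Let $P$ be the set of the fewer than $2^j$ remaining indices. For a convex function $\varphi$, Jensen's inequality on each complete block and telescoping give
$$\sum_{k\le\tau}2^{-j}\big(\varphi(w^k)-\varphi(w^k_{[j]})\big)\ge(1-2^{-j}|P|)\varphi(u)+2^{-j}\sum_{k\in P}\varphi(w^k)-\varphi(0).\tag{A.1}$$
Equality holds if $\varphi$ is linear.

Take $\varphi(w)=w_i$ and $\tau=N$. The right-hand side of (A.1) is then a convex combination of $w_i^0,\dots,w_i^N$, so it is at most $L$. Since $\sum_j\gamma_j=\frac54$, the first inequality in (4.3) follows from (4.1).

Next, $y^k=\nabla\Phi(w^k)$, and so
$$\langle y^k,w^k-w^k_{[j]}\rangle=\Phi(w^k)-\Phi(w^k_{[j]})+\frac1n\sum_iD\big((w^k_{[j]})_i,w_i^k\big).$$
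Multiply by $\gamma_j2^{-j}$, sum over $j$ and $k\le\tau$, and use (4.1). For $\varphi=\Phi$, the right-hand side of (A.1) is at least $-\Phi(0)$, and for $j=0$ it equals $\Phi(w^\tau)-\Phi(0)$. As $\frac54\Phi(0)\le m$ and $\gamma_j\ge1/(4m)$, we obtain
$$m+\sum_{k\le\tau}\langle y^k,r^k\rangle\ge\Phi(w^\tau)+\frac1{4mn}\sum_{k\le\tau}\sum_{j=0}^m2^{-j}\sum_iD\big((w^k_{[j]})_i,w_i^k\big).$$
The choices $\tau=N$ and $\tau=K$ prove the second inequality in (4.3), because $r^k=0$ for $k>N$. ∎

*Proof of Lemma 4.4.* We first show that $\varrho^2\le D$. Let $a=\psi(w)$ and $a'=\psi(u)$. Since $\psi'=\min\{\psi,\psi^2\}$, a change of variables gives
$$D(u,w)=\int_a^{a'}(y-a)\max\{y^{-1},y^{-2}\}\,dy.$$
Replacing the maximum by $y^{-1}$ gives the lower bound
$$a'-a-a\log(a'/a)\ge(\sqrt a-\sqrt{a'})^2.$$
Replacing it by $y^{-2}$ gives, with $t=\log(a/a')$, the lower bound
$$e^t-1-t\ge\tfrac14\min\{1,|t|\}^2.$$

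Now fix a row and drop its index. Let $J'$ be one of the two halves of a block $J$. For every $k\in J'$,
$$\varrho(w^{J'},w^J)\le\varrho(w^{J'},w^k)+\varrho(w^k,w^J).$$
Taking the root mean square over $k\in J'$ yields
$$\varrho(w^{J'},w^J)\le\sqrt{\delta(J')}+\sqrt{2\delta(J)}.$$

Let $I$ be a block of level $j$, let $k\in I$, and let $\{k\}=J_0\subset J_1\subset\dots\subset J_j=I$ be the blocks between them. We have $w^{J_0}=w^{k-1}$ and $\varrho(w^{k-1},w^k)\le\sqrt{\delta(J_0)}$. Hence both $w^{k-1}$ and $w^k$ lie within distance $(1+\sqrt2)\sum_l\sqrt{\delta(J_l)}$ of $w^I$. By Cauchy–Schwarz,
$$\operatorname{osc}(\bar I)^2\le24(m+1)\sum_{J\subset I}\delta(J).$$
Each block $J$ is contained in at most one block of level $j$. Summing over $I$ and over the rows proves the lemma. ∎

*Proof of Lemma 4.5.* Let $u^0=x^0$ and $u^k=\operatorname{prox}_{u^{k-1}}(-\eta A^\top\alpha^k)$. By (2.1) and Young's inequality, for every $x\in\mathbb X$,
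$$\eta\sum_k\langle\alpha^k,A(x-u^{k-1})\rangle\le\Theta+\frac{\eta^2}2\sum_k\|\alpha^k\|_1^2.$$
The remainder $\eta\sum_k\langle\alpha^k,Au^{k-1}-b^k\rangle$ does not depend on $x$. It is a sum of martingale differences with second moment at most $4\mathcal V$, where $\mathcal V:=\eta^2\sum_k\mathbb E\|\alpha^k\|_1^2$. Its expected modulus is therefore at most $2\sqrt{\mathcal V}\le1+\mathcal V$. Adding the two bounds proves the lemma. ∎

## References

[1] D. Achlioptas, *Database-friendly random projections: Johnson–Lindenstrauss with binary coins*, J. Comput. System Sci., 66 (2003), pp. 671–687.

[2] A. Alacaoglu and Y. Malitsky, *Stochastic variance reduction for variational inequality methods*, COLT, 2022.

[3] Z. Allen-Zhu, *How to make the gradients small stochastically: Even faster convex and nonconvex SGD*, NeurIPS, 2018.

[4] Z. Allen-Zhu, Z. Liao, and Y. Yuan, *Optimization algorithms for faster computational geometry*, ICALP, 2016.

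[5] J. van den Brand, Y. T. Lee, Y. P. Liu, T. Saranurak, A. Sidford, Z. Song, and D. Wang, *Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances*, STOC, 2021.

[6] J. van den Brand, Y. T. Lee, A. Sidford, and Z. Song, *Solving tall dense linear programs in nearly linear time*, STOC, 2020.

[7] S. Bubeck, M. B. Cohen, and Y. Li, *Sparsity, variance and curvature in multi-armed bandits*, ALT, 2018.

[8] Y. Carmon, A. Jambulapati, Y. Jin, and A. Sidford, *Thinking inside the ball: Near-optimal minimization of the maximal loss*, COLT, 2021, arXiv:2105.01778.

[9] Y. Carmon, A. Jambulapati, Y. Jin, and A. Sidford, *A whole new ball game: A primal accelerated method for matrix games and minimizing the maximum of smooth functions*, SODA, 2024, arXiv:2311.10886.

[10] Y. Carmon, Y. Jin, A. Sidford, and K. Tian, *Variance reduction for matrix games*, NeurIPS, 2019.

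[11] A. Chambolle, M. J. Ehrhardt, P. Richtárik, and C.-B. Schönlieb, *Stochastic primal-dual hybrid gradient algorithm with arbitrary sampling and imaging applications*, SIAM J. Optim., 28 (2018), pp. 2783–2808.

[12] A. Chambolle and T. Pock, *A first-order primal-dual algorithm for convex problems with applications to imaging*, J. Math. Imaging Vision, 40 (2011), pp. 120–145.

[13] K. L. Clarkson, E. Hazan, and D. P. Woodruff, *Sublinear optimization for machine learning*, J. ACM, 59 (2012).

[14] M. B. Cohen, Y. T. Lee, and Z. Song, *Solving linear programs in the current matrix multiplication time*, J. ACM, 68 (2021).

[15] G. Cormode and S. Muthukrishnan, *An improved data stream summary: The count-min sketch and its applications*, J. Algorithms, 55 (2005), pp. 58–75.

[16] J. Diakonikolas and G. Kornowski, *Nearly-tight oracle complexity of packing and covering linear programs*, arXiv:2611.30805, 2026.

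[17] M. D. Grigoriadis and L. G. Khachiyan, *A sublinear-time randomized approximation algorithm for matrix games*, Oper. Res. Lett., 18 (1995), pp. 53–58.

[18] I. Karmarkar, L. O'Carroll, and A. Sidford, *Solving zero-sum games with fewer matrix-vector products*, FOCS, 2025.

[19] A. Nemirovski, *Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems*, SIAM J. Optim., 15 (2004), pp. 229–251.

[20] A. Nemirovski, A. Juditsky, G. Lan, and A. Shapiro, *Robust stochastic approximation approach to stochastic programming*, SIAM J. Optim., 19 (2009), pp. 1574–1609.

[21] Y. Nesterov, *Smooth minimization of non-smooth functions*, Math. Program., 103 (2005), pp. 127–152.

[22] C.-Y. Wei and H. Luo, *More adaptive algorithms for adversarial bandits*, COLT, 2018.
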